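\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rmq}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Blow-up for the Kuramoto--Sivashinsky equation]{Finite time blow-up for the Kuramoto--Sivashinsky equation in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the global regularity problem for the Kuramoto--Sivashinsky equation in several space variables, and we answer it negatively in every dimension $N\geq16$. There are smooth periodic data, for any choice of periods, as well as Schwartz data on $\R^N$, for which the solution and its gradient become unbounded in finite time. The blow-up is asymptotically self-similar. Its profile is produced by a singular steady state of the scale invariant part of the equation. In dimensions $16$ to $45$ we show that regular steady states converge to the singular one while oscillating around it, and we deduce that there are infinitely many smooth self-similar profiles. The proofs are not computer-assisted. The dimensions $2\leq N\leq15$ remain open.
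\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the formation of singularities in the Kuramoto--Sivashinsky equation
\begin{equation}\label{KS}
\left\{
\begin{aligned}
u_t+\Delta^2u+\Delta u+|\nabla u|^2&=0 &\qquad&\text{in } (0,T)\times M,\\
u(0,\cdot)&=u_0 &&\text{in } M,
\end{aligned}
\right.
\end{equation}
where $u$ is real valued and $M$ is either $\R^N$ or a torus $\T^N=\R^N/(\ell_1\Z\times\dots\times\ell_N\Z)$. The nonlinearity is often written as $\frac12|\nabla u|^2$, which amounts to doubling $u$. The field $v=2\nabla u$ solves the vector form of the equation, $v_t+\Delta^2v+\Delta v+(v\cdot\nabla)v=0$.

The equation was derived by Kuramoto and Tsuzuki \cite{KT} for the phase of an oscillating chemical reaction, and by Sivashinsky \cite{Siv} for the position of a flame front. It has become a basic model of spatio-temporal chaos. When $N=1$, the nonlinear term does not contribute to the evolution of $\|v\|_{L^2}$. Solutions are then global \cite{Tad}, and much is known about their long time behavior \cite{NST,Otto}. When $N\geq2$ this cancellation is lost. The maximum principle, which replaces it for the viscous Burgers equation, is not available for a fourth order operator. Whether smooth solutions of \eqref{KS} exist for all time when $N\geq 2$ is a long-standing question, see for instance \cite{BBT,LT}.

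The affirmative results require some smallness or a special geometry. They cover thin domains \cite{ST,Mol,BKRZ}, small data in the absence of growing modes \cite{AM}, radial solutions in an annulus \cite{BBT}, and the equation with an added mixing drift \cite{FM}. Conditional regularity criteria can be found in \cite{LRY}. In the opposite direction, Bellout, Benachour and Titi \cite{BBT} obtained blow-up for hyperviscous equations with the nonlinearity $|\nabla u|^p$, $p>2$. For the quadratic nonlinearity, blow-up was proved by Pokhozhaev \cite{Pok} and by Galaktionov, Mitidieri and Pohozaev \cite{GMP} under non-standard boundary conditions. That phenomenon occurs already for $N=1$ and is caused by the boundary, see the discussion in \cite{LT}. To our knowledge, no singularity has been constructed for the periodic problem, or for decaying data in the whole space, in any dimension.

Our main result settles the question for all $N\geq16$.

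\begin{thm}\label{main}
Let $N\geq16$, and let $M$ be $\R^N$ or a torus $\T^N$ with arbitrary periods. There exist $T\in(0,\infty)$ and $u_0\in C^\infty(M)$, of Schwartz class if $M=\R^N$, such that the solution of \eqref{KS} is smooth on $[0,T)\times M$, and the limits
\[
\lim_{t\to T}(T-t)^{1/2}\|u(t)\|_{L^\infty},\qquad \lim_{t\to T}(T-t)^{3/4}\|\nabla u(t)\|_{L^\infty}
\]
exist and are finite and positive.
\end{thm}

Our method gives no information for $2\leq N\leq15$, and in particular none in the physical dimensions $N=2,3$. It does show that a proof of global regularity would have to use the value of the dimension.

At small scales the term $\Delta u$ is of lower order. If it is dropped, then $(T-t)^{-1/2}U(x/(T-t)^{1/4})$ is a solution in $n$ space variables exactly when
\begin{equation}\label{profile}
\Delta^2U+|\nabla U|^2+\frac12U+\frac14x\cdot\nabla U=0\qquad\text{in }\R^n.
\end{equation}
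Away from the origin, \eqref{profile} has the explicit solution
\begin{equation}\label{sing}
U^*(x)=-\frac{2(n-4)(n-6)}{|x|^2},
\end{equation}
which also solves the stationary equation
\begin{equation}\label{steady}
\Delta^2Q+|\nabla Q|^2=0.
\end{equation}
The next theorem says that in a certain range of dimensions $U^*$ is a limit of smooth solutions of \eqref{profile}.

\begin{thm}\label{thmprof}
Assume $16\leq n\leq45$. There is a sequence $(U_j)$ of smooth radial solutions of \eqref{profile} such that $U_j(0)\to-\infty$ and
\begin{equation}\label{decay}
\sup_{x\in\R^n}(1+|x|)^{2+i}|\nabla^iU_j(x)|<\infty\qquad\text{for }0\leq i\leq3 .
\end{equation}
Moreover, $U_j/U^*\to1$ uniformly outside any neighborhood of the origin as $j\to\infty$.
\end{thm}

Each of these profiles describes a singularity of the full equation in every dimension $N\geq n$, located on a submanifold $\Sigma=\{z=0\}$ of codimension $n$. Here the transversal coordinate $z\in\R^n$ is defined as follows. If $M=\T^N$, or if $M=\R^N$ and $N=n$, then $z=(x_1,\dots,x_n)$. If $M=\R^N$ and $N>n$, we write $x=(x',x'')\in\R^{N-n+1}\times\R^{n-1}$ and set $z=(|x'|-1,x'')$. Thus $\Sigma$ is a point, a subtorus or a sphere. We fix $d>0$ such that $8d$ is smaller than $1$ and than all the periods, and a function $\chi\in C_c^\infty(\{|z|<2d\})$ equal to $1$ for $|z|\leq d$.

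\begin{thm}\label{thmpde}
Let $N\geq n$, and let $U$ be a smooth solution of \eqref{profile} that satisfies \eqref{decay}. There exist $T>0$, $\alpha\in(\frac14,\frac12)$, $K>0$ and a smooth solution $u$ of \eqref{KS} on $[0,T)\times M$, with $u_0$ of Schwartz class if $M=\R^N$, such that
\begin{equation}\label{asym}
\left\|\nabla^i\left(u(t)-\frac{\chi(z)}{(T-t)^{1/2}}\,U\Big(\frac{z}{(T-t)^{1/4}}\Big)\right)\right\|_{L^\infty(M)}\leq K(T-t)^{-\alpha-i/4}\qquad\text{for }0\leq i\leq3 .
\end{equation}
Outside any neighborhood of $\Sigma$, the solution stays bounded as $t\to T$.
\end{thm}

In particular, for $16\leq N\leq45$ there are solutions that blow up at a single point, with infinitely many different profiles. We make no claim about their stability.

We now explain how the proofs work. The guiding idea is taken from the work of Bonheure, Casteras and F\"oldes \cite{BCF} on the stationary Keller--Segel equation. There, radial solutions that are large at the origin converge to a singular solution. Near the origin they are governed by a scale invariant equation, whose regular solutions oscillate around the singular one in dimensions $3$ to $9$ by a theorem of Joseph and Lundgren \cite{JL}. If the singular solution satisfies the boundary condition, then the oscillation forces infinitely many regular solutions to satisfy it too. In our problem the boundary condition is the decay at infinity, and $U^*$ satisfies it. For second order parabolic problems, this mechanism is known to produce self-similar profiles, see \cite{Troy,BQ,CRS} for the semilinear heat equation and \cite{HMV} for chemotaxis. Our matching is close in spirit to that of Collot, Rapha\"el and Szeftel \cite{CRS}.

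The first task is to find an analog of the Joseph--Lundgren theorem for \eqref{steady}. Results of this type for $\Delta^2Q=Q^p$ were proved in \cite{GG,FGK}, but \eqref{steady} has no variational structure. In a logarithmic variable it becomes an autonomous equation of third order, and $U^*$ becomes an equilibrium, which is a spiral sink when $16\leq n\leq45$. We have to show that the regular orbit falls into this sink. For $n\geq18$, a classical Lyapunov function of Barbashin \cite{Bar} suffices. For $n=16,17$ we correct it by an explicit polynomial of degree four.

The second task comes from the order of \eqref{profile}. Decay at infinity imposes two conditions, and the zero counting of \cite{BCF} has no counterpart. We meet one condition by adding a constant to the steady state, and the other by adjusting the phase of the oscillation. This requires two non-degeneracy properties of the linearization at $U^*$. One follows from the Phragm\'en--Lindel\"of principle, and the other from a Mellin--Barnes integral.

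Finally, the passage from a profile to a solution of \eqref{KS} needs no information on the unstable eigenvalues of the profile. We combine the Lyapunov--Perron method with a simple version of the inner--outer gluing used for instance in \cite{DPW}.

Section \ref{secsing} studies \eqref{profile} near $U^*$. The steady states are analyzed in Section \ref{secsteady}. Theorem \ref{thmprof} is proved in Section \ref{secmatch}, and Theorems \ref{thmpde} and \ref{main} in Section \ref{secpde}. The letter $K$ denotes positive constants that may change from one occurrence to the next.

\section{Solutions close to the singular solution}\label{secsing}

In Sections \ref{secsing}--\ref{secmatch} we assume $16\leq n\leq45$, and we set
\[
a=n-4,\qquad b=n-6,\qquad A=a+b-4,\qquad B=ab-4(a+b),\qquad C=4ab,
\]
\[
P(s)=(s-4)(s+a)(s+b)=s^3+As^2+Bs-C.
\]
For a radial function $U$ we write
\begin{equation}\label{change}
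U(r)=r^{-2}V(\zeta),\qquad \zeta=\ln r,\qquad D=\frac{d}{d\zeta},\qquad W=(D-2)V=r^3\,\partial_rU .
\end{equation}
Then $\Delta U=r^{-4}(D+a)W$ and $\Delta^2U=r^{-6}P(D)W$. Hence, for $r>0$, \eqref{profile} is equivalent to
\begin{equation}\label{eqV}
P(D)W+W^2+\frac14e^{4\zeta}DV=0,
\end{equation}
and \eqref{steady} is obtained by omitting the last term. The singular solution corresponds to the constants $V^*=-C/2$ and $W^*=C$. With
\[
p(s)=P(s)+2C=s^3+As^2+Bs+C,\qquad q(s)=(s-2)p(s),
\]
the difference $F=V-V^*$ satisfies
\begin{equation}\label{eqF}
q(D)F+\frac14e^{4\zeta}DF+(DF-2F)^2=0 .
\end{equation}

\begin{lem}\label{roots}
The roots of $p$ are $-\mu$, $\lambda=-\sigma+i\omega$ and $\bar\lambda$, where $\omega>0$ and $0<\sigma<a<\mu$. Furthermore, $AB>C$, and $AB>2C$ if $n\geq18$.
\end{lem}

\begin{proof}
The quotient $AB/C=(2n-14)(\frac14-\frac1a-\frac1b)$ increases with $n\geq16$. It equals $6/5$ for $n=16$ and $44/21$ for $n=18$. This proves the last assertion. By the Routh--Hurwitz criterion, all the roots of $p$ have negative real part.

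On $(-\infty,-a]$ we have $p'>0$, and $p(-a)=2C>0$. So $p$ has exactly one root $-\mu$ in this interval, and it is simple. On $[-a,-b]$ and on $[4,\infty)$ we have $P\geq0$. For $s\in(-b,4)$,
\[
-P(s)\leq(4-s)(s+n-5)^2\leq\tfrac{4}{27}(n-1)^3<8ab=2C .
\]
The strict inequality holds because $(n-1)^3/(ab)$ increases with $n\geq16$, and $44^3=85184<86346=54\cdot41\cdot39$. Therefore the other two roots are not real. Finally, $2\sigma=A-\mu<b-4$.
\end{proof}

\begin{rmq}
For $7\leq n\leq15$ one has $AB<C$, and $p$ has a root with positive real part. For $n\geq46$ all the roots of $p$ are real. This is the origin of the range of dimensions in Theorem \ref{thmprof}.
\end{rmq}

The next lemma describes the solutions of the linearized equation
\begin{equation}\label{lin}
q(D)F+\frac14e^{4\zeta}DF=0 .
\end{equation}
Items (ii) and (iii) are the non-degeneracy properties mentioned in the introduction.

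\begin{lem}\label{basis}
The space of real solutions of \eqref{lin} has a basis $F_2$, $\re F_\lambda$, $\im F_\lambda$, $G$ with the following properties.
\begin{itemize}
\item[(i)] As $\zeta\to-\infty$,
\[
F_2=e^{2\zeta}+O(e^{6\zeta}),\qquad F_\lambda=e^{\lambda\zeta}+O(e^{(4-\sigma)\zeta}),\qquad G=e^{-\mu\zeta}+o(e^{-\mu\zeta}),
\]
and these expansions can be differentiated.
\item[(ii)] $F_2$ is unbounded as $\zeta\to+\infty$.
\item[(iii)] As $\zeta\to+\infty$, $G$ and all its derivatives are $O(e^{-c\zeta})$ for every $c>0$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\nu\in\{2,\lambda\}$. By Lemma \ref{roots}, $q(\nu+4k)\neq0$ for all integers $k\geq1$. Define
\[
F_\nu(\zeta)=e^{\nu\zeta}\varphi_\nu(e^{4\zeta}),\qquad \varphi_\nu(\tau)=\sum_{k\geq0}\beta_k\tau^k,\qquad \beta_0=1,\quad \beta_{k+1}=-\frac{(\nu+4k)\beta_k}{4q(\nu+4k+4)} .
\]
Since $|\beta_k|\leq K^k/(k!)^3$, the function $\varphi_\nu$ is entire and $|\varphi_\nu(\tau)|\leq\exp(K|\tau|^{1/3})$. The recursion shows that $F_\nu$ solves \eqref{lin}. By the Phragm\'en--Lindel\"of principle in a sector of opening $2\pi$, an entire function of order less than $1/2$ that is bounded on a ray is constant. The function $\varphi_2$ is not constant, because $\beta_1\neq0$. It is thus unbounded on $(0,\infty)$, which gives (ii).

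To construct $G$, set
\[
\Psi(s)=\frac{4^s}{\Gamma(1+s/4)}\prod_{\nu\in\{2,\lambda,\bar\lambda,-\mu\}}\Gamma\Big(\frac{s+\nu}{4}\Big),\qquad
\tilde G(\zeta)=\frac1{2\pi i}\int_{\re s=c}e^{-s\zeta}\Psi(s)\,ds,\qquad c>\mu .
\]
The function $\Psi$ is holomorphic for $\re s>\mu$. By Stirling's formula it decays exponentially as $|\im s|\to\infty$, uniformly in vertical strips. Hence $\tilde G$ is smooth and independent of $c>\mu$, and it satisfies (iii). It is real because $\Psi(\bar s)=\overline{\Psi(s)}$. The functional equation of $\Gamma$ gives
\[
q(-s)\Psi(s)=\frac{s+4}{4}\,\Psi(s+4),
\]
and after a shift of the contour this says that $\tilde G$ solves \eqref{lin}. Since $\sigma<\mu$, for small $\delta>0$ the only pole of $\Psi$ in $\{\re s\geq\mu-\delta\}$ is $s=\mu$. It is simple, with residue $\varrho\neq0$. Moving the contour to $\re s=\mu-\delta$, we find $\tilde G=\varrho e^{-\mu\zeta}+O(e^{-(\mu-\delta)\zeta})$, and likewise for the derivatives. We take $G=\tilde G/\varrho$. The four solutions are linearly independent by (i).
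\end{proof}

We now construct the solutions of \eqref{eqF} with the right behavior at infinity. The Cauchy data of $F$ at $\zeta$ are denoted by $J_\zeta F=(F,DF,D^2F,D^3F)(\zeta)$.

\begin{prop}\label{exterior}
There exist $\zeta_1>0$ and a smooth map $\Pi$ from a neighborhood of $0\in\R^4$ to $\R^2$, with $\Pi(0)=0$, such that the following holds.
\begin{itemize}
\item[(i)] If $F$ solves \eqref{eqF} near $\zeta_1$ and $\Pi(J_{\zeta_1}F)=0$, then $F$ extends to $[\zeta_1,\infty)$, and $|J_\zeta F|\leq K|J_{\zeta_1}F|$ for all $\zeta\geq\zeta_1$.
\item[(ii)] Set $\Lambda F=\Pi'(0)J_{\zeta_1}F$. Then $\Lambda F_2=(1,0)$, and the vectors $\Lambda F_2$, $\Lambda\re F_\lambda$, $\Lambda\im F_\lambda$ span $\R^2$.
\end{itemize}
\end{prop}

\begin{proof}
Let $r=e^\zeta$, $\rho=\frac34r^{4/3}$ and $\eta=(r^3DF,\ r^{5/3}D^2F,\ r^{1/3}D^3F)$. Since $d/d\rho=r^{-4/3}D$, equation \eqref{eqF} becomes
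\begin{equation}\label{sysinf}
\frac{dF}{d\rho}=r^{-13/3}\eta_1,\qquad \frac{d\eta}{d\rho}=\mathsf A\eta+r^{-1}\mathcal N(r,F,\eta),\qquad
\mathsf A=\begin{pmatrix}0&1&0\\0&0&1\\-\frac14&0&0\end{pmatrix}.
\end{equation}
Here $\mathcal N$ is a polynomial of degree two in $(F,\eta)$, without constant term, whose coefficients are bounded for $r\geq1$. The matrix $\mathsf A$ has one negative eigenvalue, with eigenvector $e_-$, and two eigenvalues with positive real part. Let $\pi_-$ and $\pi_+$ be the corresponding spectral projections. The bounded solutions of \eqref{sysinf} on $[\rho_1,\infty)$ are exactly the bounded continuous solutions of
\begin{align*}
F(\rho)&=h_1+\int_{\rho_1}^\rho r^{-13/3}\eta_1\,d\rho',\\
\eta(\rho)&=h_2e^{(\rho-\rho_1)\mathsf A}e_-+\int_{\rho_1}^\rho e^{(\rho-\rho')\mathsf A}\pi_-\frac{\mathcal N}{r}\,d\rho'-\int_\rho^\infty e^{(\rho-\rho')\mathsf A}\pi_+\frac{\mathcal N}{r}\,d\rho'
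\end{align*}
for some $h=(h_1,h_2)\in\R^2$. The integral terms define a quadratic polynomial map on the space of bounded continuous functions. Its linear part has norm $O(e^{-\zeta_1})$, where $\zeta_1$ corresponds to $\rho_1$. Fix $\zeta_1$ so large that this norm is less than $1/2$.

By the implicit function theorem, for small $h$ there is a solution of size $O(|h|)$ that depends smoothly on $h$. Since $F(\rho_1)=h_1$ and $\pi_-\eta(\rho_1)=h_2e_-$, the Cauchy data of these solutions at $\zeta_1$ form a smooth surface through $0\in\R^4$. Its tangent plane at $0$ consists of the data of those solutions of \eqref{lin} for which $(F,\eta)$ is bounded on $[\zeta_1,\infty)$. Let $\Pi$ be a submersion that defines this surface near $0$. Then (i) holds.

Lemma \ref{basis} (ii) and (iii) give $\Lambda F_2\neq0$ and $\Lambda G=0$. As $\Lambda$ maps the solution space of \eqref{lin} onto $\R^2$, we obtain (ii) after a linear change of coordinates in $\R^2$.
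\end{proof}

\section{Convergence and oscillation of the regular steady state}\label{secsteady}

In this section primes denote derivatives in $\zeta$. With $W=CX$, the stationary equation \eqref{steady} reads $P(D)X+CX^2=0$, that is,
\begin{equation}\label{eqX}
X'''+AX''+BX'+C(X^2-X)=0 .
\end{equation}
The equilibrium $X=0$ has eigenvalues $4,-a,-b$. From now on, $X$ denotes the solution on its unstable manifold such that
\begin{equation}\label{Xstart}
X(\zeta)=e^{4\zeta}+O(e^{8\zeta})\qquad\text{as }\zeta\to-\infty,
\end{equation}
with the corresponding expansions for the derivatives. The equilibrium $X=1$ represents $U^*$, and its characteristic polynomial is $p$.

\begin{prop}\label{conv}
The solution $X$ is defined on $\R$ and satisfies $0<X<3/2$. Moreover, $(X,X',X'')\to(1,0,0)$ as $\zeta\to+\infty$.
\end{prop}

\begin{proof}
Let $(-\infty,\zeta^*)$ be the maximal interval on which $X$ is defined and $0<X<3/2$. In this proof we write
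\[
x=X-1,\qquad y=X',\qquad w=X''+AX',\qquad f=x+x^2,
\]
so that
\begin{equation}\label{sys}
x'=y,\qquad y'=w-Ay,\qquad w'=-By-Cf .
\end{equation}

\noindent\textbf{Step 1.} \emph{On $(-\infty,\zeta^*)$ the functions $y$ and $w$ are bounded, and}
\begin{equation}\label{apriori}
-9\leq4x-5\leq y\leq3,\qquad w\geq-9(a+b).
\end{equation}

Set $Y=X-X'/4$ and $Z=Y+Y'/b$. Then \eqref{eqX} is equivalent to
\[
X'=4(X-Y),\qquad Y'=b(Z-Y),\qquad Z'=a(X^2-Z).
\]
Since $Y$ and $Z$ are bounded near $-\infty$,
\[
Z(\zeta)=\int_0^\infty ae^{-as}X(\zeta-s)^2\,ds,\qquad Y(\zeta)=\int_0^\infty be^{-bs}Z(\zeta-s)\,ds .
\]
Hence $0<Y,Z\leq9/4$. We have $y=4(X-Y)$ and $w=4[(a+b)X-aY-bZ]$, which gives the boundedness and the lower bounds. Next, $X'\leq4X$ implies $X(\zeta-s)\geq e^{-4s}X(\zeta)$ for $s\geq0$. Consequently
\[
Y\geq\frac{ab}{(a+8)(b+8)}X^2\geq\frac13X^2,\qquad y\leq4X-\frac43X^2\leq3 .
\]

This proves Step 1. In particular, if $\zeta^*<\infty$, then the solution extends beyond $\zeta^*$, and
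\begin{equation}\label{exit}
x\in\{-1,\tfrac12\}\quad\text{and}\quad fy\geq0\qquad\text{at }\zeta=\zeta^* .
\end{equation}
Indeed, $f=0$ if $x=-1$, while $f>0$ and $y\geq0$ if $x=\frac12$.

In the next two steps we find a polynomial $H(x,y,w)$ and a constant $c>0$ such that
\begin{gather}
H'\leq-cy^2\qquad\text{on }(-\infty,\zeta^*),\label{H1}\\
H\geq H(-1,0,0)\qquad\text{at }\zeta=\zeta^*,\ \text{ if }\zeta^*<\infty.\label{H2}
\end{gather}

\noindent\textbf{Step 2.} \emph{Construction of $H$ for $n\geq18$.}

Consider Barbashin's function
\[
E=\frac{w^2}2+\frac{By^2}2+Cfy+AC\Big(\frac{X^3}3-\frac{X^2}2\Big).
\]
By \eqref{sys},
\begin{equation}\label{Eprime}
E'=-(AB-C-2Cx)y^2 .
\end{equation}
We have $E(-1,0,0)=0$. The last term of $E$ vanishes at $X=0$ and at $X=3/2$, so \eqref{exit} yields
\begin{equation}\label{Eexit}
E\geq\tfrac12(w^2+By^2)\qquad\text{at }\zeta=\zeta^* .
\end{equation}
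If $n\geq18$, then $AB>2C$. Since $x\leq\frac12$, the function $H=E$ satisfies \eqref{H1} and \eqref{H2}.

\smallskip
\noindent\textbf{Step 3.} \emph{Construction of $H$ for $n=16$ and $n=17$.}

In these cases $(A,B,C)$ equals $(18,32,480)$ and $(20,47,572)$, and $a+b$ equals $22$ and $24$, respectively. Let $\Theta=A^2+\frac32B$ and $H=\Theta E+R$, where
\[
R=\frac23w^3+By^2w+\frac23(AB-C)y^3+2Cxyw+ACx(1+2x)y^2+2C^2\Big(\frac{x^3}3+\frac{x^4}4\Big).
\]
Differentiating along \eqref{sys}, we get
\begin{align*}
R'={}&-(2w^2+By^2+2Cxy)(By+Cf)\\
&+\big[2Byw+2(AB-C)y^2+2Cxw+2ACx(1+2x)y\big](w-Ay)\\
&+\big[2Cyw+AC(1+4x)y^2+2C^2xf\big]y\\
={}&-2Cx^2(w-Ay)^2-2\Theta Cxy^2-C(2A^2+B)x^2y^2+\big[3AC-B(2A^2+B)+4ACx\big]y^3 .
\end{align*}
The term in $xy^2$ cancels the one coming from \eqref{Eprime}. Hence $H'\leq-\Phi(x,y)y^2$, with
\[
\Phi(x,y)=\Theta(AB-C)+C(2A^2+B)x^2-\big[3AC-B(2A^2+B)+4ACx\big]y .
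\]
The function $\Phi$ is affine in $y$. By \eqref{apriori}, it is enough to check its sign at $y=3$ and at $y=4x-5$:
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|c|c}
 & n=16 & n=17\\ \hline
\Phi(x,y) & 35712+326400x^2-(34560x+4160)y & 173144+484484x^2-(45760x-5489)y\\
\Phi(x,3) & 23232-103680x+326400x^2 & 189611-137280x+484484x^2\\
\Phi(x,4x-5) & 56512+156160x+188160x^2 & 145699+250756x+301444x^2
\end{array}
\]
The four quadratic polynomials in the last two rows have negative discriminant. This proves \eqref{H1}.

Assume now that $\zeta^*<\infty$. For both values of $x$ in \eqref{exit} we have $x(1+2x)=1$ and $|x|\leq1$. Moreover, the last term of $R$ is minimal at $x=-1$. Using \eqref{Eexit}, $w\geq-9(a+b)$ and $y\geq-9$, we obtain at $\zeta=\zeta^*$
\[
H-H(-1,0,0)\geq\Big(\frac\Theta2-6(a+b)\Big)w^2-2C|yw|+\Big(\frac{\Theta B}2+AC-9(a+b)B-6(AB-C)\Big)y^2 .
\]
The right hand side equals
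\[
54w^2-960|yw|+7680y^2\quad(n=16),\qquad 91.25\,w^2-1144|yw|+10136.75\,y^2\quad(n=17).
\]
Both forms have negative discriminant, and \eqref{H2} follows.

\smallskip
\noindent\textbf{Step 4.} \emph{Conclusion.}

By \eqref{Xstart}, $H\to H(-1,0,0)$ as $\zeta\to-\infty$, and $y>0$ near $-\infty$. So \eqref{H1} shows that $H$ is non-increasing and strictly less than $H(-1,0,0)$. In view of \eqref{H2}, this forces $\zeta^*=\infty$. The orbit is bounded by Step 1. By \eqref{H1} and the invariance principle, its limit set at $+\infty$ is an invariant subset of $\{y=0\}$. It therefore consists of equilibria. The equilibrium $(x,y,w)=(-1,0,0)$ is excluded by the value of $H$, and the only other one is $(0,0,0)$.
\end{proof}

Next we show that the convergence is oscillatory. The sign argument below is a standard one for cyclic feedback systems, compare \cite{MS}.

\begin{lem}\label{osc}
There is a complex number $c_1\neq0$ such that $X=1+\re(c_1e^{\lambda\zeta})+o(e^{-\sigma\zeta})$ as $\zeta\to+\infty$. This expansion can be differentiated twice.
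\end{lem}

\begin{proof}
The orbit converges to a hyperbolic sink with simple eigenvalues $\lambda,\bar\lambda,-\mu$, where $\sigma<\mu$. By the classical asymptotic theory near a sink \cite[Chapter X]{Har}, there are two possibilities. Either the lemma holds, or the orbit lies on the strong stable manifold, in which case $X-1=c_2e^{-\mu\zeta}(1+o(1))$ with $c_2\neq0$, and likewise for the derivatives. Suppose that we are in the second case. The functions
\[
x_1=X-1,\qquad x_2=-(D-4)x_1,\qquad x_3=(D+b)(D-4)x_1
\]
satisfy
\[
x_1'=4x_1-x_2,\qquad x_2'=-bx_2-x_3,\qquad x_3'=-ax_3-C(X+1)x_1 .
\]
Since $\mu>b$, all three have the sign of $c_2$ for large $\zeta$. On any interval where this is so, the functions $e^{-4\zeta}|x_1|$, $e^{b\zeta}|x_2|$ and $e^{a\zeta}|x_3|$ are decreasing, because $X+1>0$. Going backward in $\zeta$, none of them can therefore reach zero. Thus $x_1,x_2,x_3$ have the same sign on all of $\R$. This is impossible, since $(x_1,x_2,x_3)\to(-1,-4,4b)$ as $\zeta\to-\infty$.
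\end{proof}

We return to the variables \eqref{change} by setting
\[
W_0=CX,\qquad V_0(\zeta)=-\int_\zeta^\infty e^{2(\zeta-s)}W_0(s)\,ds .
\]
Then $(D-2)V_0=W_0$ and $P(D)W_0+W_0^2=0$. By \eqref{Xstart}, Proposition \ref{conv} and Lemma \ref{osc},
\begin{equation}\label{V0}
\lim_{\zeta\to-\infty}e^{-2\zeta}V_0(\zeta)=:Q_0\in(-\infty,0),\qquad V_0=V^*+\re(c_0e^{\lambda\zeta})+o(e^{-\sigma\zeta})\quad\text{as }\zeta\to+\infty,
\end{equation}
where $c_0=Cc_1/(\lambda-2)\neq0$. The last expansion can be differentiated three times.

\section{Self-similar profiles: proof of Theorem \ref{thmprof}}\label{secmatch}

We first construct solutions of \eqref{profile} near the origin by perturbing a concentrated steady state. For $(\theta,\kappa)\in\R^2$, consider the solution
\[
F^{\theta,\kappa}=\re(c_0e^{i\theta}F_\lambda)+\kappa F_2
\]
of \eqref{lin}. Let $\zeta_1$ be as in Proposition \ref{exterior}.

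\begin{prop}\label{interior}
Let $\Omega\subset\R^2$ be a closed disk. For every large integer $j$ and every $(\theta,\kappa)\in\Omega$, there is a smooth radial solution $U=r^{-2}V$ of \eqref{profile} in $\{r\leq e^{\zeta_1}\}$, such that $J_{\zeta_1}V$ depends continuously on $(\theta,\kappa)$. With $L=(\theta+2\pi j)/\omega$, we have $U(0)\to-\infty$ and
\begin{equation}\label{limit}
e^{\sigma L}(V-V^*)\to F^{\theta,\kappa}\qquad\text{in }C^3_{\rm loc}((-\infty,\zeta_1])
\end{equation}
as $j\to\infty$, uniformly for $(\theta,\kappa)\in\Omega$.
\end{prop}

\begin{proof}
We use the weights
\[
m(\zeta)=\min\{e^{2\zeta},e^{-\sigma\zeta}\},\qquad\tilde m(\zeta)=\min\{e^{4\zeta},e^{-\sigma\zeta}\}.
\]
For $\zeta_0<0$, to be fixed below, we work with continuous functions on $(-\infty,\zeta_0]$ and the norm
\[
\|\xi\|=\sup_{\zeta\leq\zeta_0}\frac{|\xi(\zeta)|}{e^{4\zeta}m(\zeta+L)} .
\]

\noindent\textbf{Step 1.} \emph{A linear estimate.}

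Let $\Xi(\cdot,s)$ be the solution of $P(D)\xi+2W_0\xi=0$ with $(\xi,\xi',\xi'')(s)=(0,0,1)$. The function $W_0$ is integrable on $(-\infty,0)$, and $W_0-C$ is integrable on $(0,\infty)$. The limiting operators $P(D)$ and $p(D)$ have simple characteristic roots, with largest real parts $4$ and $-\sigma$. Gronwall's inequality, applied to the fundamental matrix on each half-line, gives
\[
|\partial_\zeta^i\Xi(\zeta,s)|\leq K\,\tilde m(\zeta)/\tilde m(s)\qquad\text{for }s\leq\zeta,\quad 0\leq i\leq2 .
\]
Since $(m/\tilde m)(s)=\max\{1,e^{-2s}\}$, we have $\int_{-\infty}^\zeta e^{4s}(m/\tilde m)(s+L)\,ds\leq e^{4\zeta}(m/\tilde m)(\zeta+L)$. Hence
\[
\mathcal Gg(\zeta)=\int_{-\infty}^\zeta\Xi(\zeta+L,s+L)g(s)\,ds
\]
solves $P(D)\xi+2W_0(\cdot+L)\xi=g$, and
\begin{equation}\label{green}
\|D^i\mathcal Gg\|\leq K\|g\|\qquad\text{for }0\leq i\leq2,
\end{equation}
with $K$ independent of $L$ and $\zeta_0$.

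\smallskip
\noindent\textbf{Step 2.} \emph{Construction of the solution on $(-\infty,\zeta_0]$.}

Define the real number $k=k(\theta,\kappa)$ by
\begin{equation}\label{defk}
\re(c_0e^{i\theta}e^{\lambda\zeta_0})+ke^{2\zeta_0}=F^{\theta,\kappa}(\zeta_0).
\end{equation}
We look for $V$ in the form
\begin{equation}\label{ansatz}
V(\zeta)=V_0(\zeta+L)+ke^{2\zeta-\sigma L}+I\xi(\zeta),\qquad I\xi(\zeta)=-\int_\zeta^{\zeta_0}e^{2(\zeta-s)}\xi(s)\,ds .
\end{equation}
Then $W=W_0(\cdot+L)+\xi$, and \eqref{eqV} holds provided that
\begin{equation}\label{fixed}
\xi=-\mathcal G\Big[\frac{e^{4\zeta}}4\big(V_0'(\zeta+L)+2ke^{2\zeta-\sigma L}\big)+\frac{e^{4\zeta}}4(\xi+2I\xi)+\xi^2\Big].
\end{equation}

We estimate the three terms in the bracket. By \eqref{Xstart} and \eqref{V0}, $|V_0'|\leq Km$. The function $e^{-2\zeta}m(\zeta+L)$ is non-increasing, and it equals $e^{-\sigma L}$ at $\zeta=0$. It follows that, for $\zeta\leq\zeta_0$,
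\[
e^{2\zeta-\sigma L}\leq m(\zeta+L),\qquad |\xi(\zeta)|+2|I\xi(\zeta)|\leq2e^{4\zeta_0}\|\xi\|\,m(\zeta+L).
\]
So the first term has norm at most $K(1+|k|)$, and the second has norm at most $e^{4\zeta_0}\|\xi\|$. For the third we use
\[
\|\xi\tilde\xi\|\leq\delta_L\|\xi\|\,\|\tilde\xi\|,\qquad\delta_L=\sup_{\zeta\leq0}e^{4\zeta}m(\zeta+L)=\max\{e^{-4L},e^{-\sigma L}\}.
\]
Fix $\zeta_0<0$ such that $F_2(\zeta_0)>0$ and $Ke^{4\zeta_0}\leq\frac14$, with $K$ from \eqref{green}. Then $k$ is bounded on $\Omega$. Since $\delta_L\to0$, for large $j$ the right hand side of \eqref{fixed} is a contraction of a ball $\{\|\xi\|\leq K_\Omega\}$, where $K_\Omega$ does not depend on $j,\theta,\kappa$. Its fixed point satisfies
\begin{equation}\label{xibound}
|D^i\xi(\zeta)|\leq Ke^{4\zeta}m(\zeta+L)\leq Ke^{-\sigma L}e^{(4-\sigma)\zeta}\qquad\text{for }0\leq i\leq2 .
\end{equation}
For fixed $j$, the map $(\theta,\kappa)\mapsto\xi$ is continuous into $C^2_{\rm loc}((-\infty,\zeta_0])$. Indeed, along a convergent sequence of parameters, the fixed points are precompact by \eqref{xibound} and the differential equation. By dominated convergence, every limit point solves \eqref{fixed} in the same ball, where the solution is unique.

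\smallskip
\noindent\textbf{Step 3.} \emph{Regularity at the origin.}

By \eqref{V0}, \eqref{ansatz}, \eqref{xibound} and $m\leq1$, the function $U=r^{-2}V$ has the limit
\[
U(0)=Q_0e^{2L}+ke^{-\sigma L}-\int_{-\infty}^{\zeta_0}e^{-2s}\xi(s)\,ds=Q_0e^{2L}+O(1),
\]
which tends to $-\infty$ as $j\to\infty$. Also, $\partial_rU=r^{-3}W=O(r)$ as $r\to0$. Thus $U$ is Lipschitz near the origin, and $\Delta^2U$ is bounded in a punctured ball. Since $U$ is bounded and $n>4$, a cut-off argument shows that \eqref{profile} holds across the origin in the sense of distributions. By elliptic regularity, $U$ is smooth.

\smallskip
\noindent\textbf{Step 4.} \emph{Proof of \eqref{limit}.}

It is enough to consider a sequence $j\to\infty$ along which the parameters converge to some $(\theta,\kappa)\in\Omega$. By \eqref{xibound} and the equation for $\xi$, a subsequence of $e^{\sigma L}\xi$ converges in $C^2_{\rm loc}((-\infty,\zeta_0])$ to a function $\xi_\infty=O(e^{(4-\sigma)\zeta})$. By \eqref{V0}, \eqref{ansatz} and the choice of $L$,
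\[
e^{\sigma L}(V-V^*)\to F:=\re(c_0e^{i\theta}e^{\lambda\zeta})+ke^{2\zeta}+I\xi_\infty\qquad\text{in }C^3_{\rm loc}((-\infty,\zeta_0]).
\]
Passing to the limit in \eqref{eqF}, we see that $F$ solves \eqref{lin}. Lemma \ref{basis} (i) gives $(D-2)(F-F^{\theta,\kappa})=o(e^{-\sigma\zeta})$ as $\zeta\to-\infty$. By the same lemma, $F-F^{\theta,\kappa}$ has no component along $G$, $\re F_\lambda$ or $\im F_\lambda$, so it is a multiple of $F_2$. It vanishes at $\zeta_0$ by \eqref{defk}, while $F_2(\zeta_0)>0$. Hence $F=F^{\theta,\kappa}$, and \eqref{limit} holds on $(-\infty,\zeta_0]$.

Finally, the zero function solves \eqref{eqF} on $[\zeta_0,\zeta_1]$, and solutions depend smoothly on their Cauchy data. Therefore, for large $j$, $V$ extends up to $\zeta_1$, and both \eqref{limit} and the continuity in $(\theta,\kappa)$ persist.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmprof}]
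By Proposition \ref{exterior} (ii), and because $c_0\neq0$,
\[
\Lambda F^{\theta,\kappa}=\big(\kappa+h(\theta),\ \gamma\sin(\theta-\theta^*)\big)
\]
for some smooth function $h$, some $\theta^*\in\R$ and some $\gamma\neq0$. This map has a non-degenerate zero at $(\theta^*,-h(\theta^*))$. Let $\Omega$ be a small closed disk centered at this zero, so that the Brouwer degree of the map on $\Omega$ is $\pm1$. For the solutions given by Proposition \ref{interior}, the continuous maps
\[
(\theta,\kappa)\mapsto e^{\sigma L}\,\Pi\big(J_{\zeta_1}(V-V^*)\big)
\]
converge to $\Lambda F^{\theta,\kappa}$ uniformly on $\Omega$ as $j\to\infty$. For every large $j$ they consequently have a zero in $\Omega$.

By Proposition \ref{exterior} (i), the corresponding solution $U_j=r^{-2}V_j$ extends to $\R^n$, and $\sup_{\zeta\geq\zeta_1}|J_\zeta(V_j-V^*)|\to0$. This gives \eqref{decay}. Together with Proposition \ref{interior}, it also gives the remaining assertions.
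\end{proof}

\section{Blow-up for the full equation: proof of Theorems \ref{thmpde} and \ref{main}}\label{secpde}

We place the blow-up time at $t=0$ and work on an interval $[t_0,0)$, with $-1\leq t_0<0$. Let $U$ be as in Theorem \ref{thmpde}, and set $\bar u(t,z)=|t|^{-1/2}U(|t|^{-1/4}z)$ for $z\in\R^n$. Then
\begin{equation}\label{ubar}
\bar u_t+\Delta_z^2\bar u+|\nabla\bar u|^2=0,\qquad|\nabla^i\bar u|\leq K(|t|^{1/4}+|z|)^{-2-i}\quad\text{for }0\leq i\leq3 .
\end{equation}

Let $C_0^i$ be the space of $C^i$ functions whose derivatives of order at most $i$ vanish at infinity. On a torus the last condition is void. For $\alpha>0$, let $\cX\subset C([t_0,0);C^3_0)$ and $\cY\subset C([t_0,0);C^0_0)$ be the Banach spaces defined by the norms
\[
\|f\|_{\cX}=\sup_t\sum_{i=0}^3|t|^{\alpha+i/4}\|\nabla^if(t)\|_{L^\infty},\qquad\|g\|_{\cY}=\sup_t|t|^{1+\alpha}\|g(t)\|_{L^\infty}.
\]
The kernel of $e^{-t\Delta^2}$ is a rescaled Schwartz function. So $\|\nabla^ie^{-t\Delta^2}\phi\|_{L^\infty}\leq Kt^{-i/4}\|\phi\|_{L^\infty}$, both in Euclidean space and on a torus. We also have
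\begin{equation}\label{beta}
\int_{-\infty}^t(t-s)^{-i/4}|s|^{-1-\alpha}\,ds=K|t|^{-\alpha-i/4}\qquad\text{for }0\leq i\leq3 .
\end{equation}
Hence the Duhamel operator $\mathcal Dg(t)=\int_{t_0}^te^{-(t-s)\Delta^2}g(s)\,ds$ is bounded from $\cY$ to $\cX$, uniformly in $t_0$. The next lemma gives the same bound for the linearization at $\bar u$. The price is that the initial value can no longer be prescribed.

\begin{lem}\label{inverse}
There exists $\alpha\in(\frac14,\frac12)$ with the following property. For every $t_0$ there is a linear operator $\mathcal R:\cY(\R^n)\to\cX(\R^n)$, bounded uniformly in $t_0$, such that $f=\mathcal Rg$ satisfies
\begin{equation}\label{linpde}
f_t+\Delta^2f+2\nabla\bar u\cdot\nabla f=g\qquad\text{in }(t_0,0)\times\R^n
\end{equation}
in the sense of distributions.
\end{lem}

\begin{proof}
By scaling we may assume $t_0=-1$. On the interval $[-1,-\frac1{16}]$ the drift $\nabla\bar u$ is bounded. By Duhamel's formula, the Cauchy problem for \eqref{linpde} on this interval is well posed in $C^3_0(\R^n)$, for right hand sides that are continuous with values in $C^0_0$. If $f$ is the solution with $g=0$ and $f(-1)=\phi$, set $S\phi(z)=f(-\frac1{16},\frac z2)$. Let $S_0$ be the same operator for the equation without drift. Then
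\[
S_0^k\phi(z)=\big(e^{-(1-16^{-k})\Delta^2}\phi\big)(2^{-k}z).
\]
The powers of $S_0$ are thus uniformly bounded on $C_0^3$, and its spectrum lies in the closed unit disk.

We claim that $S-S_0$ is compact. Up to a dilation, $(S-S_0)\phi$ equals
\[
-2\int_{-1}^{-1/16}e^{-(-\frac1{16}-s)\Delta^2}\big(\nabla\bar u(s)\cdot\nabla f(s)\big)\,ds .
\]
For $\|\phi\|_{C^3}\leq1$ and $s\in[-1,-\frac1{16}]$, the functions $\nabla\bar u(s)\cdot\nabla f(s)$ are bounded in $C^1$ and decay uniformly at infinity, by \eqref{ubar}. So they lie in a compact subset of $C^0_0$. For each $\delta>0$, the integral over $[-1,-\frac1{16}-\delta]$ then lies in a compact subset of $C^3_0$. The remaining part has norm $O(\delta^{1/4})$, and the claim follows.

By the analytic Fredholm theorem, the spectrum of $S$ outside the closed unit disk is discrete. Choose $\alpha\in(\frac14,\frac12)$ such that the circle of radius $16^\alpha$ does not meet it. Let $\pi_{\rm in}$ and $\pi_{\rm out}$ be the Riesz projections for the inside and the outside of this circle. They are real, and $S$ is invertible on the range of $\pi_{\rm out}$.

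Given $g\in\cY$ and an integer $k\geq0$, set $g_k(t,z)=16^{-k}g(16^{-k}t,2^{-k}z)$ for $t\in[-1,-\frac1{16}]$. Solve \eqref{linpde} with right hand side $g_k$ and zero data at $t=-1$, and let $h_k(z)$ be the value of the solution at $(-\frac1{16},\frac z2)$. Then $\|g_k\|_{L^\infty}+\|h_k\|_{C^3}\leq K16^{\alpha k}\|g\|_{\cY}$. The sequence
\[
\phi_k=\sum_{0\leq l<k}S^{k-1-l}\pi_{\rm in}h_l-\sum_{l\geq k}S^{k-1-l}\pi_{\rm out}h_l
\]
satisfies $\phi_{k+1}=S\phi_k+h_k$ and $\|\phi_k\|_{C^3}\leq K16^{\alpha k}\|g\|_{\cY}$. Let $f_k$ solve \eqref{linpde} with right hand side $g_k$ and $f_k(-1)=\phi_k$, and define
\[
\mathcal Rg(t,z)=f_k(16^kt,2^kz)\qquad\text{for }-16^{-k}\leq t\leq-16^{-k-1}.
\]
The recursion for $\phi_k$ says that consecutive pieces agree at their common endpoint. Since $\bar u$ is self-similar, $\mathcal Rg$ solves \eqref{linpde}. The bounds on $\phi_k$ and $g_k$ give $\|\mathcal Rg\|_{\cX}\leq K\|g\|_{\cY}$.
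\end{proof}

\begin{proof}[Proof of Theorem \ref{thmpde}]
A solution on $\T^n$ is also a solution on $\T^N$, so in the periodic case we may assume $N=n$. If $M=\R^N$ and $N>n$, we restrict $\cX(M)$ and $\cY(M)$ to functions that are radial in $x'$. In all cases, on the set $\{|z|<4d\}$ our functions depend only on $z$, and scalar products of gradients can be computed in the variable $z$. On this set the Laplacian equals $\Delta_z$ or $\Delta_z+\frac{N-n}{1+z_1}\partial_{z_1}$. Hence
\[
\Delta^2+\Delta=\Delta_z^2+\mathcal B,
\]
where $\mathcal B$ is a differential operator of order at most three with smooth bounded coefficients. Let $\alpha$ be as in Lemma \ref{inverse}. In Steps 1--3, the constants do not depend on $t_0$.

\smallskip
\noindent\textbf{Step 1.} \emph{The approximate solution.}

Set $\hat u=\chi\bar u$. By \eqref{ubar},
\[
\hat e:=\hat u_t+\Delta^2\hat u+\Delta\hat u+|\nabla\hat u|^2=\mathcal B\hat u+[\Delta_z^2,\chi]\bar u+\big(|\nabla(\chi\bar u)|^2-\chi|\nabla\bar u|^2\big).
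\]
The first term on the right is $O(|t|^{-5/4})$. The other two are supported in $\{d\leq|z|\leq2d\}$, and they are bounded. Therefore
\begin{equation}\label{e0}
\|\hat e\|_{\cY}\leq K|t_0|^{\alpha-1/4}.
\end{equation}

\noindent\textbf{Step 2.} \emph{An approximate inverse of the linearization.}

Let $\mathcal Lf=f_t+\Delta^2f+\Delta f+2\nabla\hat u\cdot\nabla f$. Fix $\tilde\chi\in C_c^\infty(\{|z|<4d\})$ equal to $1$ for $|z|\leq2d$. For $g\in\cY(M)$, define
\[
f_1=\mathcal Dg,\qquad\tilde g=-2\nabla\hat u\cdot\nabla f_1,\qquad f_2=\mathcal R\tilde g,\qquad\mathcal Pg=f_1+\tilde\chi f_2 .
\]
Here $\tilde g$ is supported in $\{|z|<2d\}$ and is regarded as a function on $\R^n$. Since $|\nabla\hat u|\leq K|t|^{-3/4}$, we have $\|\tilde g\|_{\cY}\leq K\|g\|_{\cY}$. So the norms of $f_1$, $f_2$ and $\mathcal Pg$ in $\cX$ are at most $K\|g\|_{\cY}$. Using that $\tilde\chi=1$ near the support of $\hat u$, we find $\mathcal L\mathcal Pg=g+\mathcal Eg$, where
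\[
\mathcal Eg=\Delta f_1+[\Delta_z^2,\tilde\chi]f_2+\mathcal B(\tilde\chi f_2)+2\tilde\chi\nabla(\hat u-\bar u)\cdot\nabla f_2 .
\]
The function $\nabla(\hat u-\bar u)$ vanishes for $|z|<d$, so it is bounded. Thus $\mathcal Eg$ is a combination, with bounded coefficients, of derivatives of $f_1$ and $f_2$ of order at most three. Consequently
\begin{equation}\label{e1}
\|\mathcal Eg\|_{\cY}\leq K|t_0|^{1/4}\|g\|_{\cY}.
\end{equation}

\noindent\textbf{Step 3.} \emph{The fixed point.}

The function $u=\hat u+\mathcal Pg$ solves the equation in \eqref{KS} if
\begin{equation}\label{fixg}
g=-\hat e-\mathcal Eg-|\nabla\mathcal Pg|^2 .
\end{equation}
By the definition of the norms,
\begin{equation}\label{e2}
\|\nabla f\cdot\nabla\tilde f\|_{\cY}\leq|t_0|^{1/2-\alpha}\|f\|_{\cX}\|\tilde f\|_{\cX}.
\end{equation}
The powers of $|t_0|$ in \eqref{e0}, \eqref{e1} and \eqref{e2} are positive. So for small $|t_0|$, the right hand side of \eqref{fixg} is a contraction of the unit ball of $\cY(M)$. We obtain a distributional solution $u\in C([t_0,0);C_0^3(M))$ with $u-\hat u\in\cX$. This is the estimate \eqref{asym}.

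Bounded solutions of the linear equation $f_t+\Delta^2f=g$ are determined by their initial values, so $u$ satisfies Duhamel's formula. By the usual bootstrap, $u$ is smooth for $t>t_0$, and all its derivatives are bounded on compact time intervals in $(t_0,0)$.

If $M=\R^N$, then $u(t_0)=\hat u(t_0)+\tilde\chi f_2(t_0)$ has compact support. Regard the equation as a linear one, with drift $\nabla u$, which is bounded on $[t_0,t]$ for each $t<0$. The kernel estimates also hold in $L^\infty$ with any polynomial weight. Hence $u(t)$ decays faster than any power of $|x|$. By interpolation, $u(t)$ is a Schwartz function for each $t\in(t_0,0)$. We take $u_0=u(t_0/2)$ and $T=|t_0|/2$.

\smallskip
\noindent\textbf{Step 4.} \emph{Boundedness away from $\Sigma$.}

Fix $\varepsilon\in(0,\frac12-\alpha)$ such that $\alpha/\varepsilon$ is not an integer. Suppose that, for some $\beta\in(0,\alpha]$,
\begin{equation}\label{away}
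|\nabla^iu|\leq K|t|^{-\beta-i/4}\quad\text{for }0\leq i\leq3,\ \text{ outside each neighborhood of }\Sigma,
\end{equation}
with $K$ depending on the neighborhood. By Step 3 and \eqref{ubar}, this holds for $\beta=\alpha$. Let $\psi$ be a smooth function that vanishes near $\Sigma$ and equals $1$ outside a slightly larger neighborhood. Then
\[
|(\partial_t+\Delta^2)(\psi u)|\leq K\big(|t|^{-\beta-3/4}+|t|^{-2\beta-1/2}\big)\leq K|t|^{-1-\beta+\varepsilon}.
\]
If $\beta>\varepsilon$, then Duhamel's formula and \eqref{beta} give \eqref{away} with $\beta-\varepsilon$ in place of $\beta$. After finitely many steps we reach $\beta<\varepsilon$. The right hand side above is then integrable in time, and $\psi u$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $n=16$, and let $U$ be one of the profiles of Theorem \ref{thmprof} with $U(0)<0$. It tends to zero at infinity, so it is not constant. For any $N\geq16$, let $u$ be the solution given by Theorem \ref{thmpde}. Since $\alpha<\frac12$, the estimates \eqref{asym} and \eqref{decay} yield
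\[
(T-t)^{1/2}\|u(t)\|_{L^\infty}\to\|U\|_{L^\infty},\qquad(T-t)^{3/4}\|\nabla u(t)\|_{L^\infty}\to\|\nabla U\|_{L^\infty}\qquad\text{as }t\to T .
\]
Both limits are finite and positive.
\end{proof}

\end{document}
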